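\documentclass[a4paper,10pt]{amsart}
\usepackage[top=80pt,bottom=65pt,left=70pt,right=70pt]{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb,amscd}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
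\newcommand{\bE}{\mathbf{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\pin}{p^{\mathrm{in}}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Non-displaceable Gelfand--Cetlin fibers and the Langlands dual group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a compact semisimple Lie group. To every unipotent element $g$ centralizing a fixed regular nilpotent element of the Langlands dual group, over a non-archimedean valued field of characteristic zero, we attach a symplectic quasi-state on a co-adjoint $K$-orbit. The orbit is the Cartan projection of $g$, and the construction commutes with the moment maps of all semisimple subgroups. For $K=\SO(n)$ this yields explicit non-displaceable Lagrangian Gelfand--Cetlin fibers. Every non-trivial orbit with $n\geq 5$ has a continuum of them, and for quadrics we prove that all other fibers are displaceable.
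\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a compact connected Lie group and $\cO_\lambda$ a co-adjoint $K$-orbit. The invariant functions of a chain of subgroups Poisson commute on $\cO_\lambda$. For the standard chains in $\mathrm{U}(n)$ and $\SO(n)$ they form a completely integrable system, the \emph{Gelfand--Cetlin system} (\emph{GC system}) of Guillemin and Sternberg \cite{GS}. Cho--Kim--Oh \cite{CKO1} in the unitary case, and Cho--Kim \cite{CK} in the orthogonal case, proved that all GC fibers are smooth and isotropic and determined which of them are Lagrangian. The question behind these works is which fibers cannot be displaced by a Hamiltonian diffeomorphism.

For unitary orbits this question has been studied through the disk potential of Nishinou--Nohara--Ueda \cite{NNU}, see \cite{Pa,NU,CKO2}. That computation needs a small resolution of the toric degeneration, which is not available in the orthogonal case \cite{Ki}. The orthogonal results known to us concern quadrics. Kim \cite{Ki} showed that the monotone torus fiber is non-displaceable, and Kawamoto \cite{Ka} showed that this torus and the Lagrangian sphere are superheavy for different quasi-states. The quadric surface contains the continuum of tori of Fukaya--Oh--Ohta--Ono \cite{FOOO}. See also \cite{BP} for the quadric threefold.

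The purpose of this article is to locate rigid subsets of co-adjoint orbits of every Lie type without counting disks. Throughout, $\K$ is a field of characteristic zero with a non-archimedean absolute value. Let $K$ be semisimple, and let $\Prim(K)$ be the space of primitive classes in $H^*(K;\K)$. By the geometric Satake correspondence, a class $\theta\in\Prim(K)$ defines a unipotent element $g_\theta$ of the Langlands dual group $\check G(\K)$. The elements so obtained are the unipotent elements centralizing a fixed regular nilpotent. The Cartan projection of $g_\theta$, that is, the list of its logarithmic singular values, is a point $\kappa(\theta)$ of the Weyl chamber of $K$. Our main theorem says that $\kappa$ computes moment maps.

\begin{thmx}[Theorem \ref{thm_main}]\label{thmA}
For every $\theta\in\Prim(K)$ there is a symplectic quasi-state $\zeta_\theta$ on $\cO_{\kappa(\theta)}$ with the following property. If $\rho\colon K'\to K$ is a homomorphism of compact connected semisimple groups and $\rho^*\colon\cO_{\kappa(\theta)}\to(\fk')^*$ is the moment map, then
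\[
\zeta_\theta(F\circ\rho^*)=\zeta_{\rho^*\theta}\bigl(F|_{\cO_{\kappa(\rho^*\theta)}}\bigr)\qquad\text{for all continuous } F\colon(\fk')^*\to\R .
\]
In particular, the preimage of $\cO_{\kappa(\rho^*\theta)}$ is superheavy. Every co-adjoint orbit occurs for a suitable pair $(\K,\theta)$.
\end{thmx}

No monotonicity of the orbit and no semisimplicity of its quantum cohomology is assumed. For the orthogonal chain the theorem becomes a piece of linear algebra. Let $Q_d\subset\C P^{d+1}$ be the quadric and $h$ its hyperplane class. Viewing $Q_{n-2}$ as the space of oriented planes in $\R^n$, let $\eu$ be the Euler class of the bundle of orthogonal complements. As in \cite{CK}, the GC functions of $\SO(m)\subset\SO(n)$ are denoted by $u_{i,m-i}$.

\begin{thmx}[Theorem \ref{thm_so}]\label{thmB}
Let $\varphi\in\K[t]$ be an odd polynomial and $y\in\K$, with $y=0$ if $n$ is odd. Let $g_m$ be the cup product with $e^{\varphi(h)}$ on $H^*(Q_{m-2};\K)$ for $3\leq m<n$, and let $g_n$ be the cup product with $e^{\varphi(h)+y\,\eu}$. Let $u_{i,m-i}$, $1\leq i\leq m/2$, be the $i$-th logarithmic singular value of $g_m$ relative to the lattice $H^*(Q_{m-2};\Z)$. Put $u_{1,1}=0$ and $\lambda=(u_{i,n-i})_i$. Then the GC fiber of $\cO_\lambda$ over $(u_{i,j})$ is a superheavy, hence non-displaceable, Lagrangian submanifold.
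\end{thmx}

The absolute value of $2$ is a free parameter here, and the lattices $H^*(Q_d;\Z)$ are sensitive to it. This has the following consequences.

\begin{thmx}[Corollary \ref{cor_continuum} and Theorem \ref{thm_quadric}]\label{thmC}
\leavevmode
\begin{enumerate}
\item Every co-adjoint $\SO(n)$-orbit with $n\geq5$, other than a point, has a continuum of non-displaceable Lagrangian GC fibers. At least one of them is not a torus.
\item For $n\geq 4$ and $\lambda=(\lambda_1,0,\dots,0)$ with $\lambda_1>0$, a GC fiber of the quadric $\cO_\lambda\cong Q_{n-2}$ is non-displaceable if and only if $u_{1,1}=0$ and, for some $v$ with $\lambda_1/(n-2)\leq v\leq\lambda_1$,
\[
u_{1,j}=\max\{0,\ \lambda_1-(n-1-j)v\}\qquad(2\leq j\leq n-2).
\]
\end{enumerate}
\end{thmx}

The fibers in (2) lie over a polygonal arc that starts at the monotone torus and ends at the Lagrangian sphere. So Theorem \ref{thmB} finds every non-displaceable fiber of a quadric. We do not know whether it does so for all orbits.

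The proof is finite dimensional. We take minimax values of generating functions over $K$, with coefficients in a complex twisted by $\theta$ and with the absolute value of $\K$ added to the action. Since $\theta$ is primitive, these values are additive up to a bounded error, and this produces a quasi-state. Bott's Morse theory on the loop group then determines its location.

Several ideas come from earlier work. The use of a $2$-adic absolute value to move a superheavy set appears in \cite{ASI}, in Floer theory on complex projective space. Quasi-states and superheavy sets are due to Entov and Polterovich \cite{EP1,EP2}. Our minimax is a non-abelian relative of Viterbo's homogenization \cite{Vi} and of Givental's nonlinear Maslov index \cite{Giv}. Tamarkin \cite{Ta} used invariant Hamiltonians on $T^*\mathrm{SU}(N)$ to prove non-displaceability in projective space. The action of the homology of the loop group on quantum cohomology, and its relation to the regular centralizer, go back to Peterson, Savelyev and Teleman \cite{LS,Sa,Te,Ch}. That circle of ideas suggested Theorem \ref{thmA}, although quantum cohomology does not enter the proof.

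The paper is organized as follows. Section \ref{sec_pre} collects facts on GC systems and loop groups. Section \ref{sec_chains} defines the twisted minimax, and Section \ref{sec_qs} builds the quasi-states. Their location is found in Section \ref{sec_loc}, which completes the proof of Theorem \ref{thmA}. Section \ref{sec_so} treats orthogonal orbits, and Section \ref{sec_quadric} contains the classification for quadrics.

\section{Gelfand--Cetlin systems and loop groups}\label{sec_pre}

Fix an invariant inner product on $\fk$, a maximal torus with Lie algebra $\ft$, and closed dominant chambers $\ft_+$ and $\ft_+^*$. Let $W$ be the Weyl group and $\Lambda\subset\ft$ the kernel of the exponential map. For $\xi\in\ft_+$ put
\[
h_\xi(p)=\max_{k\in K}\langle p,\Ad_k\xi\rangle\qquad(p\in\fk^*).
\]
This function is convex and invariant, and it equals $\langle p,\xi\rangle$ on $\ft_+^*$.

\subsection{Gelfand--Cetlin systems and quasi-states}
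Identify $\mathfrak{so}(m)^*$ with skew-symmetric matrices, so that a block diagonal matrix with entries $\lambda_i$ pairs to $\lambda_i$ with the $i$-th standard coweight. This differs from \cite{CK} by a harmless constant factor. For $A\in\cO_\lambda\subset\mathfrak{so}(n)^*$, the leading $m\times m$ block of $A$ is $\SO(m)$-conjugate to a unique dominant element $(u_{i,m-i})_{1\leq i\leq m/2}$. These functions, for $2\leq m<n$, form the GC system. By \cite[Theorem A]{CK}, every GC fiber is a smooth isotropic submanifold.

A \emph{symplectic quasi-state} on a closed symplectic manifold $M$ is a monotone functional $\zeta\colon C(M)\to\R$ with $\zeta(1)=1$, which is linear on Poisson commuting smooth functions and invariant under Hamiltonian diffeomorphisms. A non-empty closed set $X$ is \emph{superheavy} if $\min_XH\leq\zeta(H)\leq\max_XH$ for all $H$.

\begin{lemma}\label{lem_superheavy}
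If $G\geq0$ is smooth and $\zeta(G)=0$, then $X=G^{-1}(0)$ is superheavy and non-displaceable. If $X$ is an isotropic submanifold, then it is Lagrangian.
\end{lemma}

\begin{proof}
The set $X$ is non-empty by monotonicity. For any $H$ and $\eta>0$ we have $H\leq\max_XH+\eta+aG$ for large $a$, which gives the upper bound. The lower bound follows by using $-H$. If $\phi(X)\cap X=\emptyset$, a function equal to $1$ on $X$ and to $0$ on $\phi(X)$ contradicts invariance. Finally, a submanifold of less than half the dimension is displaced by a generic small Hamiltonian perturbation.
\end{proof}

\subsection{The homology of the loop group}
For any compact connected $K$, let $\Prim(K)$ be the span of the primitive classes of degree at least $3$ in $H^*(K;\K)$. The pull-back of $\theta\in\Prim(K)$ to the space of paths starting at $1$ is exact. The restriction of a primitive to the based loop group defines the suspension $\omega_\theta\in H^{\mathrm{even}}(\Omega K;\K)$, which is again a primitive class. Hence
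\[
\chi_\theta\colon H_*(\Omega K;\Z)\to\K,\qquad\chi_\theta(\sigma)=\langle e^{\omega_\theta},\sigma\rangle,
\]
is a ring homomorphism.

Assume now that $K$ is simply connected. Then $H_*(\Omega K;\Q)$ is a polynomial ring, and every ring homomorphism to $\K$ is $\chi_\theta$ for a unique $\theta$. The affine walls cut $\ft_+$ into \emph{dominant alcoves} $\fa$. Let $\fa_0$ be the fundamental one and $|\fa|$ the number of walls separating $\fa$ from $\fa_0$. Let $\mu_\fa$ be the unique vertex of $\fa$ in $\Lambda$. We identify $\Omega K$, up to homotopy, with the affine Grassmannian, and use three classical facts.

\begin{enumerate}
\item[(L1)] \cite{Bo,Mi} The Schubert classes $\sigma_\fa\in H_{2|\fa|}(\Omega K;\Z)$ form a basis. For dominant $\xi\in\Lambda$, those with $\mu_\fa\leq\xi$ in the dominance order form a basis for the homology of the Schubert variety $\Gr_{\leq\xi}$. Its fundamental class is $\sigma_\xi:=\sigma_{\xi+\fa_0}$.
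\item[(L2)] \cite{BS,Mi} Let $\gamma$ be a piecewise linear path from $0$ to an interior point $v$ of $\fa$, with velocities in the interior of $\ft_+$. At each time $t$ at which $\gamma$ crosses a wall, conjugate the part of $\exp\gamma$ over $[0,t]$ by the centralizer of $\exp\gamma(t)$. The resulting \emph{Bott--Samelson cycle} of paths from $1$ to $\exp v$ represents $\pm\sigma_\fa$.
\item[(L3)] (Peterson, see \cite[Section 9]{LS}) For dominant $\xi\in\Lambda$ we have $\sigma_\xi\,\sigma_\fa=\sigma_{\xi+\fa}$.
\end{enumerate}

\subsection{The Cartan projection}
Let $K$ be semisimple and $\check G$ its split Langlands dual group over $\Z$. The maximal torus $\check T$ has character lattice $\Lambda$. By the geometric Satake equivalence \cite{MV}, the integral intersection cohomology of $\Gr_{\leq\xi}$, modulo torsion, is a $\check G$-stable lattice $V_\xi$ in the irreducible representation of highest weight $\xi$. Cup product with a primitive class is a derivation of the fiber functor, so cup product with $e^{\omega_\theta}$ is an element
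\[
g_\theta\in\check G(\K).
\]
The elements $\omega_\theta$ fill out the centralizer of a regular nilpotent in the Lie algebra. See \cite{Gin,YZ} for these facts.

By the Cartan decomposition \cite{BT}, $g_\theta=k_1tk_2$, where $t\in\check T(\K)$ and $k_1,k_2$ are points over the valuation ring. We may arrange that the functional $\xi\mapsto\log|\xi(t)|$ is dominant, and we call it $\kappa(\theta)\in\ft_+^*$. Thus $\langle\kappa(\theta),\xi\rangle$ is the logarithm of the largest absolute value $\|g_\theta\|_\xi$ of a matrix entry of $g_\theta$ in a basis of $V_\xi$. Passing to a covering group of $K$ does not change $\kappa(\theta)$.

\begin{lemma}\label{lem_cartan}
Let $K$ be simply connected. Suppose that $\lambda\in\ft_+^*$ satisfies
\begin{align}
\langle\lambda,\mu_\fa\rangle&\geq\log|\chi_\theta(\sigma_\fa)|&&\text{for all dominant alcoves }\fa,\label{eq_A}\\
\langle\lambda,\xi\rangle&=\log|\chi_\theta(\sigma_\xi)|&&\text{for all dominant $\xi\in\Lambda$ fixed by the stabilizer }W_\lambda.\label{eq_B}
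\end{align}
Then $\lambda=\kappa(\theta)$.
\end{lemma}

\begin{proof}
On $\Gr_{\leq\xi}$ we have $e^{\omega_\theta}=\sum_{\mu_\fa\leq\xi}\chi_\theta(\sigma_\fa)\sigma^\fa$. The dual classes $\sigma^\fa$ are integral, so they preserve $V_\xi$. The cap product with the fundamental class, from the cohomology to the homology of $\Gr_{\leq\xi}$, factors through integral intersection cohomology. Hence $\chi_\theta(\sigma_\xi)$ is a matrix coefficient of $g_\theta$ between an integral vector and an integral covector. Therefore
\[
|\chi_\theta(\sigma_\xi)|\leq\|g_\theta\|_\xi\leq\max_{\mu_\fa\leq\xi}|\chi_\theta(\sigma_\fa)| .
\]
Write $\kappa=\kappa(\theta)$. It follows that $\lambda-\kappa$ is non-negative on $\ft_+$ and vanishes on the face of $\ft_+$ corresponding to $\lambda$. So $(\lambda-\kappa,\kappa)\geq0$ and $(\lambda-\kappa,\lambda)=0$, whence $|\lambda-\kappa|^2\leq0$.
\end{proof}

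\section{Twisted chains on generating families}\label{sec_chains}

\subsection{Normed complexes}
A \emph{normed complex} is a $\Z/2$-graded complex over $\K$ with a bounded differential and an orthogonal basis, meaning that $\|\sum a_ix_i\|=\max|a_i|\,\|x_i\|$. The \emph{level} of a chain is $\ell(x)=\log\|x\|$. The level of a homology class is the infimum over its representatives. Cones and tensor products are normed by their obvious bases.

A bounded chain map is an \emph{equivalence} if its cone has a bounded contraction. A collection of maps, homotopies or equivalences is \emph{uniform} if all the operator norms involved have a common bound. A complex is \emph{tame} if it is equivalent to a finite dimensional one. Cones of bounded maps between tame complexes are tame. We put
\[
\depth C=\inf\{b\mid\text{every cycle $z$ equals $\partial y$ for some $y$ with }\ell(y)\leq\ell(z)+b\}.
\]

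\begin{lemma}\label{lem_normed}\leavevmode
\begin{enumerate}
\item Let $f$ be a map between free, non-negatively graded complexes over $\Z$, filtered by assigning levels to basis elements. Suppose that $f$ preserves the filtration and is a quasi-isomorphism on each subcomplex $\{\ell<a\}$. Then the cone of $f\otimes\K$ has a contraction of norm at most $e$.
\item Consider complexes that are direct sums of $r$ pieces, with triangular and uniformly bounded differentials and maps. A map that is a uniform equivalence on each piece is a uniform equivalence. A composite of $r$ maps, each uniformly null-homotopic on each piece, is uniformly null-homotopic.
\item For homology classes, $\ell(a\otimes a')=\ell(a)+\ell(a')$.
\item If $C$ and $C'$ are tame, then $\depth(C\otimes C')\geq\min\{\depth C,\depth C'\}-1$.
\item Let $f$ be a bounded map between complexes equivalent to $\K$, and let $a\neq0$ be a homology class of the source. Then $\depth\cone(f)\geq\ell(a)-\ell(f_*a)$.
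\end{enumerate}
\end{lemma}

\begin{proof}
(1) Define an integral contraction $s$ of the cone by induction on degree. For a basis element $x$, the cycle $x-s\partial x$ lies in the acyclic subcomplex $\{\ell<\ell(x)+1\}$. Let $sx$ be a primitive there. The bound follows because integers have absolute value at most $1$.

(2) A map that is null-homotopic on each piece is homotopic to a strictly triangular one. This proves the second claim. The first follows by applying the second to the identity of the cone.

For (3) and (4), note that each chain in our complexes lies in a finite dimensional subcomplex. By Gaussian elimination, such a subcomplex is an orthogonal sum of pieces $\K z$ and $\K y\to\K\,\partial y$ (cf.\ \cite{UZ}). Statement (3) is clear for such sums, and so it holds in general.

(4) Let $b$ be less than both depths. Choose a cycle $z_0\in C$ with no primitive of level at most $t=\ell(z_0)+b$. Since $C$ is tame, the levels of the cycles $z_0-\partial y$ with $\ell(y)\leq t$ are bounded below. Let $z$ be one of these cycles, with $\ell(z)\leq\ell(z_0)$ and $\ell(z)$ less than the infimum plus $1$. Then $\ell(z-\partial y)>\ell(z)-1$ whenever $\ell(y)\leq\ell(z)+b$. Choose $z'\in C'$ likewise.

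Suppose that $z\otimes z'=\partial Y$, and pass to finite dimensional subcomplexes carrying these chains. In an orthogonal decomposition, some component of $z$ has level greater than $\ell(z)-1$ and has no primitive of level at most $\ell(z)+b$. The corresponding coordinate functional $\phi$ satisfies
\[
\phi(z)=1,\qquad\|\phi\|<e^{1-\ell(z)},\qquad\|\phi\circ\partial\|<e^{-\ell(z)-b}.
\]
Choose $\phi'$ likewise. From $(\phi\otimes\phi')(\partial Y)=1$ we get $\ell(Y)>\ell(z)+\ell(z')+b-1$.

(5) If $f_*a=0$, the cone is not acyclic. Otherwise, let $z$ represent $f_*a$. A primitive of $(0,z)$ in the cone has a first component representing $\pm a$.
\end{proof}

\subsection{Coefficients}
Let $Y$ be a compact semi-algebraic set, such as $K$ or $K\times K$. A \emph{weighted space} over $Y$ is a triple $\bE=(E,\pi,S)$, where $\pi\colon E\to Y$ and $S\colon E\to\R$ are continuous. We use normalized singular chains, and give a simplex the level $\max S$.

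An \emph{open complex} on $Y$ consists of semi-algebraic open sets $U_1,\dots,U_r$, each with a parity, and an odd strictly triangular matrix $\delta$ over $\K$. We require $\delta^2=0$, and $\delta_{ij}=0$ unless $U_j\subset U_i$. This is a $\Z/2$-graded complex of sheaves $\cF=\bigoplus\K_{U_i}$. It defines the normed complex
\[
C(\bE;\cF)=\Bigl(\bigoplus_iC_*(\pi^{-1}U_i;\K),\ \pm\partial+\delta\Bigr).
\]
Open complexes can be pulled back by semi-algebraic maps, and they have exterior products.

Below, \emph{natural} means commuting with every system of chain maps $C_*(\pi^{-1}U)\to C_*(\pi'^{-1}U)$ that is compatible with inclusions of open sets $U\subset Y$.

\begin{lemma}\label{lem_compare}
If $\cF$ and $\cF'$ are quasi-isomorphic, then $C(\bE;\cF)$ and $C(\bE;\cF')$ are joined by a natural zigzag of equivalences, uniformly in $\bE$.
\end{lemma}

\begin{proof}
Triangulate $Y$ compatibly with all the open sets involved, and write $\st\tau$ for the open star of a simplex. Replace each $\K_U$ by its resolution $\bigoplus\K_{\st\tau_k}$, where the sum is over flags $\tau_0<\dots<\tau_k$ of open simplices in $U$. By the Mayer--Vietoris theorem, the induced map on integral chains is a quasi-isomorphism on every set $\pi^{-1}U\cap\{S<a\}$. By Lemma \ref{lem_normed}(1),(2) it gives a uniform equivalence.

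So we may assume that all the open sets are stars. The sheaves $\K_{\st\tau}$ are projective among sheaves constructible for the triangulation. Hence $\cF$ and $\cF'$ are chain homotopy equivalent, by finite matrices that respect inclusions. The same matrices act on chains, with norms independent of $\bE$.
\end{proof}

Let $\theta\in\Prim(K)$. Let $A(U)$ be the product over all degrees of the spaces of Sullivan polynomial forms on $U$, with coefficients in $\K$ \cite{FHT}. Represent $\theta$ by a closed odd form $\Theta$, and triangulate $K$. The assignment
\[
\tau\mapsto\bigl(A(\st\tau),\ d+\Theta\bigr)
\]
is a constructible complex of sheaves $\cL_\theta$. On a contractible set we have $\Theta=d\eta$, and multiplication by $e^\eta$ removes the twist. So the cohomology of $\cL_\theta$ is locally constant, even and of rank one. For the same reason $\cL_\theta$ is independent of the choices up to quasi-isomorphism, and it is compatible with pull-back. Since $\theta$ is primitive, the product of forms gives
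\begin{equation}\label{eq_mult}
\cL_\theta\boxtimes\cL_\theta\simeq\mathrm{mult}^*\cL_\theta\qquad\text{on }K\times K .
\end{equation}
Attaching finitely many copies of $\K_{\st\tau}$ in order of increasing $\dim\tau$, we obtain an open complex $\cF_\theta$ of stars with a quasi-isomorphism $\cF_\theta\to\cL_\theta$. We fix it and write $C(\bE)=C(\bE;\cF_\theta)$.

\subsection{The twisted minimax}
The product of weighted spaces over $K$ is
\[
\bE\bE'=\bigl(E\times E',\ \pi\cdot\pi',\ S+S'\bigr).
\]
A homomorphism $\rho\colon K'\to K$ sends $\bE'$ to $\rho_*\bE'=(E',\rho\pi',S')$. Let $\pt$ be a point lying over $1$, with $S=0$.

Fix an open ball $B\subset\fk$ about $0$. Its radius $\epsilon$ is taken smaller than the convexity radius, and so small that $\exp B$ lies in a contractible compact semi-algebraic set. An \emph{elementary family} is a weighted space $(B,\exp,S)$ with $S$ smooth, proper and bounded below. A \emph{generating family} over $K$ is a finite product of push-forwards of elementary families of compact connected groups.

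\begin{proposition}\label{prop_chains}\leavevmode
\begin{enumerate}
\item $C(\bE)\otimes C(\bE')$ and $C(\bE\bE')$ are joined by a zigzag of uniform equivalences. It is compatible with maps of weighted spaces and with cross products by cycles lying over $1$.
\item $C(\rho_*\bE';\cF_\theta)$ and $C(\bE';\cF_{\rho^*\theta})$ are joined by a natural zigzag of uniform equivalences.
\item For a generating family $\bE$, the inclusion of the origin induces an isomorphism $H(C(\pt))\to H(C(\bE))$, and non-zero classes have finite level. If $S$ is convex with minimum at the origin on each factor, then $C(\bE)$ is equivalent to $\K$.
\item Let $z$ be an integral cycle in the fiber $\pi^{-1}(1)$ of a generating family. Contracting $E$ to the origin maps this fiber to $\Omega K$. The map $C(\pt)\to C(\bE)$, $x\mapsto z\times x$, induces $\chi_\theta([z])$ times the isomorphism in {\rm(3)}.
\end{enumerate}
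\end{proposition}

\begin{proof}
(1) The set $\{S+S'<a\}$ is the union of the open sets $\{S<b\}\times\{S'<a-b\}$. By the Eilenberg--Zilber and Mayer--Vietoris theorems, the cross product on each summand satisfies the hypothesis of Lemma \ref{lem_normed}(1). So $C(\bE)\otimes C(\bE')\to C(\bE\times\bE';\cF_\theta\boxtimes\cF_\theta)$ is a uniform equivalence. Now use \eqref{eq_mult} and Lemma \ref{lem_compare}. The compatibilities follow from naturality and from associativity of the cross product.

(2) This is Lemma \ref{lem_compare} on $K'$.

(3) By (1), (2) and Lemma \ref{lem_normed}(3), it suffices to treat an elementary family. Over a contractible set containing $\exp B$, the complex $\cF_\theta$ is quasi-isomorphic to the constant sheaf. So $C(\bE)$ is equivalent to $C_*(B;\K)$, in which the class of a point has level $\inf S$. In the convex case the radial contraction does not increase $S$.

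(4) Write $\pi^*\Theta=d\eta$ on $E$. Let $a_i\in A(U_i)$ be the image of the $i$-th generator of $\cF_\theta$. Integration of $e^\eta\pi^*a_i$ over chains in $\pi^{-1}U_i$ defines a chain map $C(\bE)\to\K$, which is non-zero on the class of the origin. On the fiber over $1$, the form $\eta$ is closed and represents $\omega_\theta$. So this chain map takes $z\times x$ to $\langle e^{\omega_\theta},z\rangle$ times its value on $x$.
\end{proof}

\begin{definition}
Fix a generator of $H(C(\pt))$. The \emph{twisted minimax} $c(\bE)\in\R$ of a generating family is the level of its image in $H(C(\bE))$.
\end{definition}

From now on, $O(1)$ denotes a quantity bounded in terms of the fixed data $K$, $\theta$, $B$ and $\cF_\theta$, and of $\rho$ where a homomorphism is named. Proposition \ref{prop_chains}(1) and Lemma \ref{lem_normed}(3) give
\begin{equation}\label{eq_add}
c(\bE\bE')=c(\bE)+c(\bE')+O(1).
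\end{equation}

\section{Quasi-states from generating families}\label{sec_qs}

\subsection{Deformations}
A \emph{critical pair} of a generating family is a pair $(w,p)\in E\times\fk^*$ with $dS_w=\langle p,\pi^{-1}d\pi_w\rangle$. Its \emph{incoming momentum} is $\pin=\Ad^*_{\pi(w)}p$, where $\Ad_g^*p=p\circ\Ad_{g^{-1}}$. In a product $\bE\bE'$, the pair $((w,w'),p)$ is critical exactly when $(w',p)$ is critical for $\bE'$ and $(w,\Ad^*_{\pi'(w')}p)$ is critical for $\bE$.

Let $\beta_0(v)=-\log(1-|v|^2/\epsilon^2)$ on $B$, and let $H_0\geq0$ be its Legendre transform. Then $H_0(p)/|p|\to\epsilon$ and $H_0(p)-\epsilon|p|\to-\infty$ as $p\to\infty$. Let $\mathcal I$ be the space of smooth invariant functions on $\fk^*$ that are constant outside a compact set. A function $H\in H_0+\mathcal I$ with positive definite Hessian is called \emph{admissible}. Its Legendre transform $\beta$ defines an elementary family
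\[
\bE(H)=(B,\exp,\beta),\qquad\text{and we put}\qquad\bT=\bE(H_0).
\]
By invariance, $\nabla\beta(v)$ is fixed by $\Ad^*_{\exp tv}$. Hence the left-trivialized differential of $\beta\circ\log$ at $\exp v$ is $\nabla\beta(v)$. So the critical pairs of $\bE(H)$ are the pairs $(\nabla H(p),p)$, and they have $\pin=p$.

A \emph{deformation} $\bE_s$, $0\leq s\leq1$, of a generating family is a smooth variation $S_s$ of the functions on its factors, with $S_s-S_0$ bounded. Put $\Delta(\bE_\bullet)=c(\bE_1)-c(\bE_0)$. By \eqref{eq_add}, $\Delta$ is additive under products up to $O(1)$.

\begin{lemma}\label{lem_moser}
If $\partial_sS_s(w)\leq0$ at every critical pair $(w,p)$ of every $\bE_s$, then $\Delta(\bE_\bullet)\leq O(1)$.
\end{lemma}

\begin{proof}
After multiplying by $\bT$ we may assume that $\pi$ is a submersion. Let $\eta>0$. At each $(s,w)$ there is a vector $X$ tangent to the fiber of $\pi$ with $\partial_sS_s+dS_s(X)<\eta$. Indeed, if $dS_s$ vanishes on the fiber, then $w$ belongs to a critical pair and we take $X=0$. A partition of unity gives a time-dependent vertical vector field with this property. Along its flow, $S_s$ grows by at most $\eta$. By properness the flow exists up to time one. It is a map over $K$ and preserves the distinguished homology class, so $c(\bE_1)\leq c(\bE_0)+\eta$.
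\end{proof}

\begin{definition}
A deformation \emph{realizes} a bounded smooth function $H$ on $\fk^*$ if $\partial_sS_s(w)=-H(p)$ and $H(\pin)=H(p)$ at every critical pair.
\end{definition}

If $\bH_\bullet$ realizes $H$, then its $m$-th power realizes $mH$ and its reverse realizes $-H$. Subtracting $sa$ from $S_s$ realizes $H+a$.

\begin{lemma}\label{lem_realize}\leavevmode
\begin{enumerate}
\item If $H$ is admissible, then $\bE(H_0+s(H-H_0))$ realizes $H-H_0$. Every function in $\mathcal I$ is realized by a deformation with $\pin=p$.
\item Every $H\in C_c^\infty(\fk^*)$ is realized by a deformation whose critical pairs satisfy $p=\phi_H^s(\pin)$, where $\phi_H^s$ is the Poisson flow of $H$.
\item If $\bH_\bullet$ realizes $F$ over $K'$, then $\rho_*\bH_\bullet$ realizes $F\circ\rho^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim of (1) is the formula for the derivative of a Legendre transform. If $G\in\mathcal I$, then $H_0+G/m$ is admissible for large $m$, and the second claim follows by taking powers. Part (3) is immediate from the definitions.

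For (2), taking powers reduces us to a $C^2$-small $H$. View $H_0+sH$ as a left-invariant Hamiltonian on $T^*K=K\times\fk^*$. Its flow conserves $\Ad^*_gp$. Since $H_0$ is a Casimir function, the flow also conserves $H$, and the time-one map takes $(1,\pin)$ to a point $(g,\phi_H^s(\pin))$. The map $\pin\mapsto g$ is a $C^1$-small, compactly supported perturbation of $\exp\circ\nabla H_0$. So it is a diffeomorphism onto $\exp B$. Let $S_s$ be the action of the trajectory, as a function of $\log g$. It equals $\beta_0$ outside a compact set. The Hamilton--Jacobi formulas give $dS_s=\langle p,g^{-1}dg\rangle$ and $\partial_sS_s=-H(p)$.
\end{proof}

\subsection{The functional $\zeta_\theta$}

\begin{proposition}\label{prop_zeta}
There is a functional $\zeta=\zeta_\theta$ on realizable functions such that, for any deformation,
\begin{equation}\label{eq_star}
\partial_sS_s\leq-H(p)\text{ at all critical pairs}\quad\Longrightarrow\quad\Delta\leq-\zeta(H)+O(1),
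\end{equation}
and the same holds with both inequalities reversed. Moreover:
\begin{enumerate}
\item $\zeta$ is monotone, and $\zeta(mH+a)=m\zeta(H)+a$ for $m\in\Z$ and $a\in\R$;
\item $H+G$ is realizable and $\zeta(H+G)=\zeta(H)+\zeta(G)$ whenever $H$ is realizable and $G\in\mathcal I$;
\item $\zeta_\theta(F\circ\rho^*)=\zeta_{\rho^*\theta}(F)$ for $F\in C_c^\infty((\fk')^*)$;
\item $\zeta(H\circ\phi_F^1)=\zeta(H)$ for $H,F\in C_c^\infty(\fk^*)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\bH_\bullet$ realize $H$, and let $\bE_\bullet$ satisfy the hypothesis of \eqref{eq_star}. At a critical pair of $\bE_s\bH_{1-s}$, the $s$-derivative is at most $-H(p')+H(p)=0$, where $p'$ is the incoming momentum of the second factor. By Lemma \ref{lem_moser},
\[
\Delta(\bE_\bullet)\leq\Delta(\bH_\bullet)+O(1).
\]
In particular, any two realizations of $H$ have the same $\Delta$ up to $O(1)$. Since $\Delta$ is additive up to $O(1)$, the limit
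\[
\zeta(H)=-\lim_{m\to\infty}\Delta(\bH_\bullet^m)/m
\]
exists and does not depend on the realization. It satisfies $\Delta(\bH_\bullet)=-\zeta(H)+O(1)$. This proves \eqref{eq_star}. The opposite inequality follows by reversing deformations.

Each of (1)--(4) now holds up to $O(1)$, and the error is removed by applying the statement to large multiples of the functions. For (1), use \eqref{eq_star}. For (2), multiply a realization of $H$ by a realization of $G$ with $\pin=p$. For (3), use Lemma \ref{lem_realize}(3) and Proposition \ref{prop_chains}(2). For (4), Lemma \ref{lem_realize}(2) gives a family $\bE$ all of whose critical pairs satisfy $\pin=\phi_F^1(p)$. Then $\bH_s\bE$ has $\partial_sS_s=-H(\phi_F^1(p))$ at critical pairs, and its $\Delta$ equals $\Delta(\bH_\bullet)+O(1)$.
\end{proof}

\begin{proposition}\label{prop_descend}
Suppose that $\zeta(G)=G(\lambda)$ for all $G\in\mathcal I$. Then $\zeta(H)$ depends only on $H|_{\cO_\lambda}$, and $\zeta$ induces a symplectic quasi-state on $\cO_\lambda$.
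\end{proposition}

\begin{proof}
Suppose that two realizable functions $H$ and $H'$ agree on $\cO_\lambda$. For $\eta>0$ we have $|H-H'|\leq\eta+G$ for some $G\in\mathcal I$ vanishing on $\cO_\lambda$. So $\zeta(H)=\zeta(H')$ by Proposition \ref{prop_zeta}(1),(2). In the same way, $\zeta$ is monotone and $1$-Lipschitz for the uniform norm on $\cO_\lambda$. Hence it extends to $C(\cO_\lambda)$, and it is homogeneous. It is invariant because every Hamiltonian diffeomorphism of $\cO_\lambda$ is a uniform limit of composites of autonomous ones.

Let $H,F\in C_c^\infty(\fk^*)$ Poisson commute on $\cO_\lambda$. Take the product of the realizations of $mH$ and $mF$ from Lemma \ref{lem_realize}(2). At its critical pairs,
\[
\partial_sS_s=-mH(\phi_{mF}^{-s}(p))-mF(p).
\]
On $\cO_\lambda$ the right side equals $-m(H+F)(p)$. So it differs from $-m(H+F)$ by at most $1+G_m$, for some $G_m\in\mathcal I$ vanishing on $\cO_\lambda$. By \eqref{eq_star} and its opposite, $m\zeta(H)+m\zeta(F)=m\zeta(H+F)+O(1)$. Now let $m\to\infty$.
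\end{proof}

\section{The location of the quasi-states}\label{sec_loc}

In this section $K$ is simply connected and $\chi=\chi_\theta$. We show that the hypothesis of Proposition \ref{prop_descend} holds with $\lambda=\kappa(\theta)$.

\subsection{Convex invariant functions}
On $\mathcal I$ the functional $\zeta$ is linear, monotone and normalized. So it is given by a probability measure $\nu$ on $\ft_+^*\cup\{\infty\}$. By \eqref{eq_add} there is a number $z_0$ with $c(\bT^m)=-mz_0+O(1)$. For a continuous invariant function $G$ such that $G-qH_0$ is constant outside a compact set, where $q$ is a positive integer, put
\[
Z(G)=qz_0+\int(G-qH_0)\,d\nu .
\]
By Lemma \ref{lem_realize}(1) and \eqref{eq_star}, we have
\begin{equation}\label{eq_Z}
c(\bE(H)^m)=-mZ(H)+O(1),
\end{equation}
uniformly in $m$ and in the admissible function $H$.

If $G$ is also convex, then $G/q$ is a uniform limit of admissible functions. To see this, mollify $G/q$ with a radial kernel and glue it back to $G/q$ far out, where the Hessian is positive definite. Then take a convex combination with a small multiple of $H_0$.

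The origin of $\bE(H)^m$ has level $-m\min H$, so $Z(H)\geq\min H$. Apply this to approximations of $\max\{H_0-M,0\}$. We get $\int\min\{H_0,M\}\,d\nu\leq z_0$ for all $M$. Therefore $\nu$ has no mass at $\infty$.

\subsection{Morse theory on the fibers}
Fix an interior point $v_0$ of $\fa_0$ and put $g_0=\exp v_0$. Let $v_\fa$ be the point of $\fa$ in the affine Weyl orbit of $v_0$. The next statement is Bott's theorem \cite{Bo} for our discrete functionals.

\begin{proposition}\label{prop_bott}
Let $H_1,\dots,H_k$ be admissible and $\bE=\bE(H_1)\cdots\bE(H_k)$. Let $L$ be the Legendre transform of $H=\sum H_j$, which is finite exactly on the ball $kB$.
\begin{enumerate}
\item The integral homology of $\pi^{-1}(g_0)\cap\{S<a\}$ maps isomorphically onto the span of the classes $\sigma_\fa$ with $L(v_\fa)<a$. If $L(v_\fa)<\infty$, then $\sigma_\fa$ is represented by a cycle in $\pi^{-1}(g_0)$ on which $S\leq L(v_\fa)$.
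\item If $L(\mu_\fa)<\infty$ and $\eta>0$, then $\sigma_\fa$ is represented by a cycle in $\pi^{-1}(1)$ on which $S<L(\mu_\fa)+\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\beta_j$ be the Legendre transform of $H_j$. The critical pairs of $\bE$ are the pairs $((v_j),p)$ with $v_j=\nabla H_j(p)$. These vectors commute. With $v=\sum v_j=\nabla H(p)$, we have $\pi=\exp v$ and $S=L(v)$. So the critical points of $S$ on $\pi^{-1}(g_0)$ correspond to the points of $(v_0+\Lambda)\cap kB$. Up to $W$, these are the points $v_\fa\in kB$.

The kernel of the Hessian is the kernel of the differential of $\exp\circ\nabla H$, which is zero because $g_0$ is regular. Hence the index does not change when the $H_j$ are deformed through admissible functions. Deform them so that all $\beta_j$ equal the same multiple of $|v|^2$ on a ball containing $v_\fa/k$. Near the critical point, $S$ is then the energy of broken geodesics, and the index is $2|\fa|$ by \cite{Bo}. All indices are even. So the homology of $\pi^{-1}(g_0)\cap\{S<a\}$ is free, and its rank in degree $2i$ is the number of $\fa$ with $|\fa|=i$ and $L(v_\fa)<a$.

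Now let $v=\nabla H(p)$ be an interior point of $\fa$. The vectors $v_j=\nabla H_j(p)$ are regular and dominant. Take the Bott--Samelson cycle of the broken line with successive increments $v_1,\dots,v_k$. On the $j$-th unit time interval, a path in this cycle is a left translate of a path $\gamma$ with $\gamma(0)=1$ and $\gamma^{-1}\dot\gamma\in\Ad_Kv_j$. Put $u(t)=t^{-1}\log\gamma(t)\in B$. By invariance and convexity,
\[
\frac{d}{dt}\bigl(t\,\beta_j(u)\bigr)=\beta_j(u)+\langle\nabla\beta_j(u),\gamma^{-1}\dot\gamma-u\rangle\leq\beta_j(\gamma^{-1}\dot\gamma)=\beta_j(v_j).
\]
So $\beta_j(\log\gamma(1))\leq\beta_j(v_j)$. Recording the $k$ increments of each path therefore gives a cycle in $\pi^{-1}(\exp v)\cap\{S\leq L(v)\}$. By (L2) it represents $\pm\sigma_\fa$.

For $v=v_\fa$, conjugation moves this cycle into $\pi^{-1}(g_0)$. The classes $\sigma_\fa$ with $L(v_\fa)<a$ span a direct summand of $H_*(\Omega K;\Z)$, of the rank computed above. This proves (1). For (2), let $v$ tend to $\mu_\fa$. The cycles stay in a compact set and $\exp v\to1$, so a small change of the last coordinate moves them into $\pi^{-1}(1)$.
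\end{proof}

\subsection{The key identity}

\begin{proposition}\label{prop_key}
Let $G$ be a convex invariant function such that $G-qH_0$ is constant outside a compact set. Let $\xi\in\Lambda$ be dominant, with $G\geq h_\xi$. Suppose that $G(p)=\langle p,\xi\rangle$ for all $p\in\ft^*$ near some point $p_0\in\supp\nu$. Then
\[
Z(G)=\log|\chi(\sigma_\xi)| .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1. A square.} Let $U$ be a small relatively open neighborhood of $p_0$ in $\ft_+^*$, so that $G=\langle\cdot,\xi\rangle$ near every point of $U$ in $\ft^*$. Choose a smooth invariant function $\psi\geq0$, compactly supported in $\Ad^*_KU$, such that $\psi(p_0)>0$ and $H_0+\psi$ is admissible. For positive integers $m$ and $N$, choose an admissible $H$ with $|qH-G|\leq1/N$, and put
\[
\bQ_1=\bT^m,\qquad\bQ_2=\bE(H_0+\psi)^m,\qquad\bG=\bE(H)^{qN}.
\]
The identity map $\iota\colon\bQ_1\to\bQ_2$ does not increase $S$.

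Since $qNH\geq h_{N\xi}-1$, the Legendre transform of $qNH$ is at most $1$ at $N\xi$. By Proposition \ref{prop_bott}(2), there is a cycle $z$ in the fiber of $\bG$ over $1$, with $S<2$ on $z$, that represents $\sigma_{N\xi}=\sigma_\xi^N$. For $j\geq0$ we obtain a commutative square of chain maps over every subset of $K$:
\begin{equation}\label{eq_square}
\begin{CD}
\bQ_1\bT^j@>{z\times}>>\bG\bQ_1\bT^j\\
@V{\iota}VV@VV{\iota}V\\
\bQ_2\bT^j@>{z\times}>>\bG\bQ_2\bT^j .
\end{CD}
\end{equation}
Let $\mathcal T_j$ be the total complex of the square of twisted complexes $C(\,\cdot\,)$. We claim that $\mathcal T_0$ is contractible, uniformly in $m$ and $N$.

\textbf{Step 2. The fiber over $g_0$.} We first show that the total complex of \eqref{eq_square} on the fibers over $g_0$ is contractible, uniformly in $m$, $N$ and $j$. Put $P_1=(m+j)H_0$ and $P_2=P_1+m\psi$. Let $L_i$ and $L_i'$ be the Legendre transforms of $P_i$ and $P_i+NG$.

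By Proposition \ref{prop_bott}(1) and Lemma \ref{lem_normed}(1), each corner is uniformly equivalent to a normed space with zero differential and orthogonal basis $\{\sigma_\fa\}$. The level of $\sigma_\fa$ is $L_i(v_\fa)$ in the left column, and within $1$ of $L_i'(v_\fa)$ in the right column. Basis elements of infinite level are omitted. The vertical maps send $\sigma_\fa$ to $\sigma_\fa$. By (L3), the horizontal maps send $\sigma_\fa$ to $\sigma_{N\xi+\fa}$, and we have $v_{N\xi+\fa}=N\xi+v_\fa$. All these classes are even, so no correction term appears when the corners are replaced by their homology. The total complex thus splits into orthogonal pieces, indexed by the alcoves of the right column.

The maps $\nabla P_1$ and $\nabla P_2$ are bijections from $\ft_+^*$ onto $\ft_+\cap(m+j)B$, and they agree off $U$. So they have the same image $V$ on $U$. Let $v'$ be dominant. When it is finite, $L_i'(v')$ is the value of the concave function $\langle p,v'\rangle-P_i(p)-NG(p)$ at its unique maximum point. This point is dominant, and it lies in $U$ exactly when $v'-N\xi\in V$. There are two cases.
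\begin{itemize}
\item If $v'-N\xi\in V$, then $L_i'(v')=L_i(v'-N\xi)$ for $i=1,2$. On the corresponding piece, both horizontal maps are uniform isomorphisms.
\item Otherwise the maximum point lies off the support of $\psi$, and $L_1'(v')=L_2'(v')$. If $v'-N\xi$ is dominant, then likewise $L_1(v'-N\xi)=L_2(v'-N\xi)$. On the corresponding piece, both vertical maps are uniform isomorphisms.
\end{itemize}
In either case the piece is uniformly contractible.

\textbf{Step 3. From the fiber to $K$.} Let $U_1,\dots,U_r$ be the stars in $\cF_\theta$. Their closures are compact and contractible. By subdividing null-homotopies, we find an integer $k$ and continuous maps $f_i$ from $U_i$ to a compact subset of $B^k$, with $\pi(f_i(u))=u^{-1}g_0$. For $x\in B^k$, let $\bar x$ be the reversed tuple with negated entries, so that $\pi(\bar x)=\pi(x)^{-1}$. Let $u\mapsto u_t$ be a contraction of $U_i$, with $u_0=u$ and with $u_1$ constant.

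Let $\bE$ be any weighted space and $w$ a point with $u=\pi(w)\in U_i$. In $\bE\bT^{2k}$ consider the two homotopies
\[
\bigl(w,\ tf_i(u),\ \overline{tf_i(u)}\bigr)\qquad\text{and}\qquad\bigl(w,\ f_i(u),\ \overline{f_i(u_t)}\bigr),\qquad0\leq t\leq1 .
\]
They lie over $u$ and $u_t$ respectively, and they raise $S$ by $O(1)$. Together they deform the stabilization $w\mapsto(w,0,0)$, over $U_i$, to a map that factors through the fiber of $\bE\bT^k$ over $g_0$. They commute with the maps in \eqref{eq_square}.

By Step 2, the stabilization $\mathcal T_j\to\mathcal T_{j+2k}$ is therefore uniformly null-homotopic on the summand belonging to each $U_i$. By Lemma \ref{lem_normed}(2), the map $\mathcal T_0\to\mathcal T_{2kr}$ is uniformly null-homotopic. On the other hand, Proposition \ref{prop_chains}(1),(3) identifies this map with the tensor product of the identity and the fixed equivalence $C(\pt)\to C(\bT^{2kr})$. So it is also a uniform equivalence. This proves the claim of Step 1.

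\textbf{Step 4. Conclusion.} Let $\alpha\colon C(\pt)\to C(\bG)$ be the cross product with $z$. By Proposition \ref{prop_chains}(1), $\mathcal T_0$ is uniformly equivalent to $\cone(\alpha)\otimes\cone(\iota)$. Both cones are tame by Proposition \ref{prop_chains}(3). So Lemma \ref{lem_normed}(4) gives
\[
\min\{\depth\cone(\alpha),\ \depth\cone(\iota)\}\leq O(1).
\]
By Lemma \ref{lem_normed}(5) and \eqref{eq_Z},
\[
\depth\cone(\iota)\geq c(\bQ_1)-c(\bQ_2)=m\int\psi\,d\nu+O(1).
\]
The integral is positive, so taking $m$ large shows that $\depth\cone(\alpha)\leq O(1)$, uniformly in $N$. Also $\|\alpha\|\leq e^2$. By Proposition \ref{prop_chains}(4), $\alpha$ multiplies the generator by $\chi(\sigma_\xi)^N$. Hence Lemma \ref{lem_normed}(5) yields $\chi(\sigma_\xi)\neq0$ and
\[
N\log|\chi(\sigma_\xi)|+c(\bG)=O(1).
\]
By \eqref{eq_Z}, $c(\bG)=-NZ(G)+O(1)$. Divide by $N$ and let $N\to\infty$.
\end{proof}

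\begin{theorem}\label{thm_location}
The measure $\nu$ is the point mass at $\kappa(\theta)$, and $\lambda=\kappa(\theta)$ satisfies \eqref{eq_A} and \eqref{eq_B}.
\end{theorem}

\begin{proof}
Let $p_0\in\supp\nu$, $\eta\in\ft_+$ and $a>\langle p_0,\eta\rangle$. For $q\epsilon>|\eta|$ and large $M$, the functions
\[
G_1=\max\{0,\ qH_0-M\},\qquad G_2=\max\{0,\ h_\eta-a,\ qH_0-M\}
\]
both satisfy the hypotheses of Proposition \ref{prop_key} with $\xi=0$. So $Z(G_1)=Z(G_2)=0$. Since $G_1\leq G_2$, the two functions agree on $\supp\nu$. Letting $M\to\infty$, we get $h_\eta\leq a$ on $\supp\nu$. Thus $\langle p,\eta\rangle\leq\langle p_0,\eta\rangle$ for all $p,p_0\in\supp\nu$ and all $\eta\in\ft_+$. By symmetry, $\supp\nu$ is a single point $\lambda$. The equation $Z(G_1)=0$ now reads $z_0=H_0(\lambda)$, so $Z(G)=G(\lambda)$ for all $G$.

For dominant $\xi\in\Lambda$, put $G_\xi=\max\{h_\xi,\ qH_0-M\}$, with $q\epsilon>|\xi|$ and $M$ large. If $\xi$ is fixed by $W_\lambda$, then $G_\xi=\langle\cdot,\xi\rangle$ near $\lambda$ in $\ft^*$. So Proposition \ref{prop_key} gives \eqref{eq_B}.

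To prove \eqref{eq_A}, take $\xi=\mu_\fa$ and an admissible $H$ with $|qH-G_\xi|\leq\delta$. By Proposition \ref{prop_bott}(2), $\sigma_\fa$ is represented in the fiber of $\bE(H)^q$ over $1$ by a cycle on which $S<2\delta$. Its $N$-th power and Proposition \ref{prop_chains}(4) give
\[
N\log|\chi(\sigma_\fa)|+c(\bE(H)^{qN})\leq2N\delta+O(1).
\]
By \eqref{eq_Z}, it follows that $\log|\chi(\sigma_\fa)|\leq\langle\lambda,\mu_\fa\rangle+3\delta$. Let $\delta\to0$. Finally, $\lambda=\kappa(\theta)$ by Lemma \ref{lem_cartan}.
\end{proof}

\subsection{Every orbit occurs}
Let $\xi_1,\dots,\xi_l\in\Lambda$ be positive multiples of the fundamental coweights. By (L1) and (L3), the ring $R=H_*(\Omega K;\Q)$ is a finite free module over the polynomial ring $P=\Q[\sigma_{\xi_1},\dots,\sigma_{\xi_l}]$. A basis is given by the alcoves in the box spanned by the $\xi_i$.

Fix $\lambda\in\ft_+^*$ and $s\geq0$. Give $\Q$ the $2$-adic absolute value with $|2|=e^{-s}$, which is trivial for $s=0$. Give $P$ the Gauss norm with $\log|\sigma_{\xi_i}|=\langle\lambda,\xi_i\rangle$. Extend it to an absolute value on an algebraic closure $\K_{\lambda,s}$ of the fraction field of $P$. Since $R$ is finite over $P$, the inclusion $P\subset\K_{\lambda,s}$ extends to homomorphisms $\chi_\theta\colon R\to\K_{\lambda,s}$.

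\begin{lemma}\label{lem_onto}
Every such $\theta$ satisfies $\kappa(\theta)=\lambda$.
\end{lemma}

\begin{proof}
Write $\kappa=\kappa(\theta)$. By \eqref{eq_A} and \eqref{eq_B}, we have $\langle\kappa-\lambda,\xi_i\rangle\geq0$, with equality when $\xi_i$ is fixed by $W_\kappa$. So $(\kappa-\lambda,\lambda)\geq0$ and $(\kappa-\lambda,\kappa)=0$. Hence $\kappa=\lambda$.
\end{proof}

\begin{theorem}\label{thm_main}
Theorem \ref{thmA} holds.
\end{theorem}

\begin{proof}
By Proposition \ref{prop_zeta}(3), we may replace semisimple groups by their universal covers. Theorem \ref{thm_location} and Proposition \ref{prop_descend} give the quasi-state $\zeta_\theta$ on $\cO_{\kappa(\theta)}$. The formula for $\zeta_\theta(F\circ\rho^*)$ is Proposition \ref{prop_zeta}(3), extended by continuity. Superheaviness follows from Lemma \ref{lem_superheavy}. The last assertion is Lemma \ref{lem_onto}.
\end{proof}

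\section{Non-displaceable Gelfand--Cetlin fibers of $\SO(n)$-type}\label{sec_so}

The \emph{logarithmic singular values} of an operator $g$, relative to a lattice, are the numbers $d_1\geq d_2\geq\cdots$ defined as follows. The sum $d_1+\dots+d_k$ is the logarithm of the largest absolute value of a $k\times k$ minor of $g$ in a basis of the lattice.

For even $n$, conjugation by $\mathrm{diag}(1,\dots,1,-1)$ identifies the two orbits whose last entries have opposite signs, and it preserves the GC system. So we may take all entries of $\lambda$ to be non-negative.

\begin{theorem}\label{thm_so}
Theorem \ref{thmB} holds.
\end{theorem}

\begin{proof}
Let $\theta_i\in H^{4i-1}(\SO(n);\K)$ be the suspension of the $i$-th power sum of the squares of the Chern roots. For even $n$, let $\theta_{\eu}$ be the suspension of the Euler class. These classes span $\Prim(\SO(n))$. On $\SO(m)$ with $m<n$, the class $\theta_i$ restricts to $\theta_i$, and $\theta_{\eu}$ restricts to zero.

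For $m\geq3$, the first standard coweight of $\SO(m)$ is minuscule. Its Schubert variety is the space $Q_{m-2}$ of loops that rotate an oriented plane once. So $H^*(Q_{m-2};\Z)$ is a stable lattice in the standard representation of the dual group. The weights of this representation are the standard coweights and their negatives. Hence, if $\kappa(\theta)=(\kappa_i)$, the logarithmic singular values of $g_\theta$ on this lattice are the numbers $\pm\kappa_i$.

Clutching along these loops produces the bundle $(\Pi\otimes_\C\cO(1))\oplus\Pi^\perp$ over $S^2\times Q_{m-2}$. Here $\Pi$ is the tautological plane bundle, whose Euler class is $\pm h$. Up to sign, the class $\omega_\theta$ is obtained by integrating the corresponding characteristic class over $S^2$. Thus
\[
\omega_{\theta_i}=\pm2i\,h^{2i-1},\qquad\omega_{\theta_{\eu}}=\pm\eu\qquad\text{on the quadric},
\]
with signs independent of $m$. So there is a class $\theta\in\Prim(\SO(n))$ whose restriction $\theta^{(m)}$ to $\SO(m)$ satisfies $g_{\theta^{(m)}}=g_m$ for all $3\leq m\leq n$.

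For even $m<n$, the class $\theta^{(m)}$ is fixed by the outer automorphism, so the last entry of $\kappa(\theta^{(m)})$ is zero. For even $n$, changing the sign of $\theta_{\eu}$ changes only the sign of the last entry of $\kappa(\theta)$. Hence we may assume that $\kappa(\theta^{(m)})=(u_{i,m-i})_i$ for all $m\geq3$.

For $\SO(2)$ the restriction of $\theta$ is zero. There the coefficients are constant, and $c(\bE)=\inf S+O(1)$. Since $\inf S=-mH(0)$ on $\bE(H)^m$, Lemma \ref{lem_realize}(1) gives $\zeta_0(F)=F(0)$.

For $2\leq m<n$, choose a smooth invariant function $G_m\geq0$ on $\mathfrak{so}(m)^*$ that vanishes exactly on the orbit of $(u_{i,m-i})_i$. The pull-backs of these functions to $\cO_\lambda$ Poisson commute. By Theorem \ref{thmA}, and by Proposition \ref{prop_zeta}(3) for $m=2$, the quasi-state $\zeta_\theta$ vanishes on each of them. So it vanishes on their sum, whose zero set is the GC fiber over $(u_{i,j})$. This fiber is an isotropic submanifold by \cite[Theorem A]{CK}. Lemma \ref{lem_superheavy} finishes the proof.
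\end{proof}

\begin{example}
Let $n=5$, and let $a$ be the linear coefficient of $\varphi$. On $Q_1$, the class $h$ is twice the class of a point. On $Q_3$ we use the basis $1,h,h^2/2,h^3/2$. Then
\[
g_3=\begin{pmatrix}1&0\\2a&1\end{pmatrix},\qquad
g_5=\begin{pmatrix}1&0&0&0\\a&1&0&0\\a^2&2a&1&0\\b&a^2&a&1\end{pmatrix},
\]
where $b\in\K$ is arbitrary. The non-zero entries of $g_4$ are $1$, $a$ and $a^2$. Suppose that $|2|=e^{-s}$, $|2a|>1$ and $|2b|>|a|^3$. Then $\lambda=(\log|b|,\log|2a|)$, $u_{1,2}=\lambda_2$ and $u_{1,3}=2\lambda_2+2s$. So when $\lambda_1>3\lambda_2>0$, the torus fibers with
\[
u_{1,1}=u_{2,2}=0,\qquad u_{1,2}=\lambda_2,\qquad2\lambda_2\leq u_{1,3}<(\lambda_1+\lambda_2)/2
\]
are all non-displaceable.
\end{example}

\begin{corollary}\label{cor_continuum}
Let $n\geq5$ and $\lambda\neq0$. There is $r>0$ such that every number in $[0,r]$ is the value of $u_{1,2}$ on some non-displaceable Lagrangian GC fiber of $\cO_\lambda$. A Lagrangian fiber with $u_{1,2}=0$ is not a torus.
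\end{corollary}

\begin{proof}
Use the notation of Lemma \ref{lem_onto}, with $K=\mathrm{Spin}(n)$. There is a non-zero element $a\in R$ of degree $2$ such that $\chi_\theta(a)$ is the linear coefficient of the polynomial $\varphi$ attached to $\theta$. Let $t^k+a_1t^{k-1}+\dots+a_k$ be the characteristic polynomial of $a$ acting on the free $P$-module $R$. Each $a_j$ is homogeneous of degree $2j$. They are not all zero, because $R$ is a domain. The largest value of $\log|\chi_\theta(a)|$, among the classes $\theta$ in Lemma \ref{lem_onto}, is
\[
\varrho(s)=\max_j\tfrac1j\log|a_j|,\qquad\text{with $|a_j|$ computed in }\K_{\lambda,s}.
\]
This is a continuous function of $s\geq0$. Since $\mathfrak{so}(n)$ is simple and $\lambda\neq0$, all $\langle\lambda,\xi_i\rangle$ are positive, and so $\varrho(0)>0$. Since $h$ generates $H^2(Q_{n-2};\Z)$, the number $\chi_\theta(a)$ is a matrix entry of $g_n$, and so $\varrho(s)\leq\lambda_1$.

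The off-diagonal entry of $g_3$ is $2\chi_\theta(a)$. Hence Theorem \ref{thm_so} provides a non-displaceable Lagrangian fiber with
\[
u_{1,2}=\max\{0,\ \varrho(s)-s\}.
\]
As $s$ varies, this takes every value in $[0,\varrho(0)]$.

A fiber with $u_{1,2}=0$ is invariant under $\SO(3)$. If it were a torus, then $\SO(3)$ would act trivially on it, since a compact connected group acting effectively on a closed aspherical manifold is abelian \cite{CR}. But the fixed set of $\SO(3)$ in $\cO_\lambda$ is a symplectic submanifold of positive codimension, and it cannot contain a Lagrangian submanifold of $\cO_\lambda$.
\end{proof}

\section{Classification of non-displaceable fibers in quadrics}\label{sec_quadric}

Let $n\geq4$ and $\lambda=(\lambda_1,0,\dots,0)$ with $\lambda_1>0$. The matrices in $\cO_\lambda\cong Q_{n-2}$ have rank two. The non-constant GC functions are $u_j:=u_{1,j}$ for $1\leq j\leq n-2$, and we put $u_{n-1}=\lambda_1$. The square $u_j^2$ is the sum of the squares of the entries above the diagonal in the leading block of size $j+1$. The GC polytope is
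\[
|u_1|\leq u_2\leq\dots\leq u_{n-2}\leq\lambda_1 .
\]
The following lemma is a version of McDuff's probes \cite{Mc} that also applies to non-torus fibers.

\begin{lemma}\label{lem_probe}
Let $2\leq j\leq n-2$. The set $\{|u_{j-1}|=y,\ u_j=x,\ u_{j+1}=w\}$ is displaceable if $w-x<x-y$. It is also displaceable if $y>0$ and $x-y<w-x$.
\end{lemma}

\begin{proof}
Either hypothesis implies $y<w$. Write the leading block of size $j+2$ as
\[
\begin{pmatrix}D&C_1&C_2\\-C_1^T&0&c\\-C_2^T&-c&0\end{pmatrix},\qquad C_1,C_2\in\R^j,
\]
and put $z=|C_1|^2-|C_2|^2+2i\langle C_1,C_2\rangle$. The rank condition gives $C_1\wedge C_2=\pm cD$. On the level set $X=\{|u_{j-1}|=y,\ u_{j+1}=w\}$ we have $|C_1|^2+|C_2|^2=w^2-y^2-c^2$. So $(c,z)$ maps $X$ to the surface
\[
\Sigma=\bigl\{(c,z)\ \big|\ |c|\leq w-y,\ |z|^2=f(c)\bigr\},\qquad f(c)=(w^2-y^2-c^2)^2-4c^2y^2 .
\]
This is a smooth sphere if $y>0$. If $y=0$, it is smooth away from the two poles $c=\pm w$.

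The functions $c$ and $z$ Poisson commute with $u_{j-1}^2$ and $u_{j+1}^2$. The flow of $c$ rotates the last two coordinates of the block. So $\{c,z\}=2iz$, after rescaling the symplectic form by a constant. The relation $|z|^2=f(c)$ then gives $\{z,\bar z\}=-2if'(c)$. Consequently, the flow of any smooth function of $(c,z)$ preserves $X$. It covers the Hamiltonian flow of the same function on the smooth part of $\Sigma$, for the area form $\pm\frac12dc\wedge d\arg z$.

The function $u_j$ descends to $\Sigma$, by $2u_j^2=w^2+y^2-c^2+\operatorname{Re}z$. Eliminating $\operatorname{Re}z$ shows that the level $\{u_j=x\}$ is a graph over the set
\[
(\operatorname{Im}z)^2+4x^2c^2=4(w^2-x^2)(x^2-y^2).
\]
For $y<x<w$ this is an ellipse. The level $x=w$ is a point. The level $x=y$ is a point if $y>0$, and an arc joining the poles if $y=0$. Since $\{u_j,c\}=\operatorname{Im}z/2u_j$, the flow of $u_j$ runs around each ellipse in time $2\pi$.

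Therefore $\{u_j>y\}$ is a smooth open disk of area $2\pi(w-y)$, and $\{u_j\geq x\}$ is a closed disk of area $2\pi(w-x)$ inside it. If $w-x<x-y$, a compactly supported Hamiltonian on the open disk displaces the closed one. Extending this Hamiltonian to a function of $(c,z)$ proves the first claim. If $y>0$, the same argument applies to the disks $\{u_j\leq x\}\subset\{u_j<w\}$ and proves the second.
\end{proof}

\begin{theorem}\label{thm_quadric}
The GC fiber over $(u_1,\dots,u_{n-2})$ is non-displaceable if and only if $u_1=0$ and there is $v\in[\lambda_1/(n-2),\lambda_1]$ such that
\begin{equation}\label{eq_arc}
u_j=\max\{0,\ \lambda_1-(n-1-j)v\}\qquad(2\leq j\leq n-2).
\end{equation}
\end{theorem}

\begin{proof}
Suppose that the fiber is non-displaceable. Conjugation by $\mathrm{diag}(-1,1,\dots,1,-1)$ is Hamiltonian and changes the sign of $u_1$, so $u_1=0$. Put $d_j=u_{j+1}-u_j$. By Lemma \ref{lem_probe}, we have $d_{j-1}\leq d_j$ for $2\leq j\leq n-2$, with equality when $u_{j-1}>0$. Let $k$ be the largest index with $u_k=0$. If $k=n-2$, then \eqref{eq_arc} holds with $v=\lambda_1$. Otherwise
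\[
0<d_k\leq d_{k+1}=\dots=d_{n-2}=:v .
\]
Then $\lambda_1-(n-1-k)v=d_k-v\leq0$. This gives \eqref{eq_arc} and $v\geq\lambda_1/(n-2)$.

Conversely, let $v$ be as in the statement. Give $\K=\Q(a)$ the Gauss norm with
\[
|a|=e^v>1,\qquad|4|=e^{\lambda_1-(n-2)v}\leq1 .
\]
Apply Theorem \ref{thm_so} with $y=0$, taking for $\varphi$ a truncation of the odd series $\log\frac{1+at}{1-at}$. On $Q_d$, with $d=m-2$, we get
\[
g_m=1+2\sum_{i\geq1}a^ih^i=-1+2b\,(b-h)^{-1},\qquad b=a^{-1}.
\]
The lattice $H^*(Q_d;\Z)$ has a basis consisting of the powers $h^i$ with $i<d/2$, the classes $h^i/2$ with $i>d/2$, and, for even $d$, two middle classes with sum $h^{d/2}$. The non-zero entries of $g_m$ in this basis are $1$, numbers $2a^i$ with $i\leq d/2$, and numbers $4a^i$ with $i\leq d$. The entry $4a^d$ occurs. Since $|2a^i|^2\leq|4a^d|$ for $i\leq d/2$, the first logarithmic singular value is
\[
\max\{0,\ \log|4a^d|\}=\max\{0,\ \lambda_1-(n-m)v\}.
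\]

It remains to check that the second one is at most $0$. Let $N$ be the rank of the lattice, so $N=d+1$ or $d+2$. Over the residue field, multiplication by $h$ has rank at least $N-2$. So $N-2$ of the singular values of the integral operator $b-h$ equal $1$. The corner entry of its adjugate $b^N(b-h)^{-1}$ is $2b^{N-1-d}$, which has absolute value at least $|2b|$. Hence the second smallest singular value of $b-h$ is at least $|2b|$. It follows that $2b(b-h)^{-1}$ is the sum of an operator of rank at most one and an integral operator. The same is then true of $g_m$, so its second singular value is at most $1$.

Thus the pattern given by Theorem \ref{thm_so} has top row $\lambda$ and satisfies \eqref{eq_arc}. Its fiber is non-displaceable.
\end{proof}

\end{document}
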